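\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\gap}{\vspace{0.15cm}}
\title{Flopping contractions of minimal fiber dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

We work over $\CC$. By a crepant contraction we mean a projective birational morphism $\pi : Y \to X$ from a smooth quasi-projective variety to a normal variety such that $K_Y$ is numerically trivial on the fibers. We call $\pi$ isolated if its exceptional locus $E$ is a single fiber. We always give $E$ the reduced structure. For an isolated crepant contraction, the inequality of Ionescu and Wi\'sniewski ([Io], [Wi 2, Theorem 3.2]) reads
$$ \dim Y \leq 2\dim E + 1. $$
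This paper is concerned with the case of equality, $\dim E = m$ and $\dim Y = 2m+1$. The basic example is the contraction of $\PP^m$ with normal bundle $\OO(-1)^{\oplus m+1}$. When $m = 1$ the equality holds for every flopping contraction of a 3-fold, and $E$ can have any number of components. Our main result shows that this does not happen in higher dimension.
\gap

{\bf Theorem (2.4)}. {\em Let $\pi : Y \to X$ be an isolated crepant contraction with $\dim Y = 2m+1$ and $\dim E = m \geq 2$. Then $E$ is irreducible, its normalization is $\PP^m$, and the normalization map $\nu : \PP^m \to E$ is a homeomorphism.}
\gap

The smoothness of $E$ and its normal bundle can then be tested on a single curve.
\gap

{\bf Theorem (2.5)}. {\em In the same situation, assume that there is a morphism $f : \PP^1 \to E$ with
$$ f^*T_Y \cong \OO(2)\oplus\OO(1)^{\oplus m-1}\oplus\OO^{\oplus e}\oplus\OO(-1)^{\oplus m+1-2e}\oplus\OO(-2)^{\oplus e}, \quad e = 0 \mbox{ or } 1. $$
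Then $E \cong \PP^m$, and $N_{E/Y}$ is isomorphic to $\OO(-1)^{\oplus m+1}$ or $\Omega^1_{\PP^m}\oplus\OO$.}
\gap

These two splitting types correspond to the $(-1,-1)$-curves and $(0,-2)$-curves of Reid [Re]. Both normal bundles occur for every $m$ (Example (2.6)). We expect that the assumption of (2.5) always holds, so that the $(1,-3)$-curves of Laufer [La] have no counterpart for $m \geq 2$, but we have not proved this. Without that assumption we determine $E$ only up to homeomorphism.

For contractions with $-K_Y$ relatively ample, Andreatta and Wi\'sniewski [A-W, Conjecture 2.6] conjectured that equality in the corresponding inequality forces the fiber to be a projective space. Kawamata [Ka 1] proved this for small contractions of 4-folds. The work of Cho, Miyaoka and Shepherd-Barron [C-M-S] describes the normalization of each component of the fiber. It does not tell how the components meet each other or themselves (cf. [H-N, 1.2]), and this is the point settled by (2.4) in the crepant case.

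The closest known results are on isolated contractions of {\em symplectic} $2m$-folds. Here the exceptional locus is $\PP^m$. This was stated in [C-M-S, Theorem 8.3] and proved by Wierzba and Wi\'sniewski [W-W] for $m = 2$. Li and Li [L-L] recently gave a proof for all $m \geq 2$, using the $\CC^*$-action on a symplectic singularity obtained by Xu--Zhuang and Odaka. In our situation neither a 2-form nor a group action is available.

We apply the results to crepant contractions which deform to isomorphisms.
\gap

{\bf Theorem (3.1)}. {\em Let $\mathcal Y \to T$ be a smooth projective family of $n$-folds over a smooth pointed curve $(T,0)$. Let $\Pi : \mathcal Y \to \mathcal X$ be a crepant contraction over $T$, with $\mathcal X$ projective over $T$, which is an isomorphism over $T \setminus \{0\}$. Let $Z$ be an irreducible component of the image of the exceptional locus, let $F$ be the reduced fiber over a general point of $Z$, and put $m = \dim F$. Then $\dim Z = n-2m$. If $m \geq 2$, then $F$ is irreducible and homeomorphic to $\PP^m$. If moreover $Z$ is a point and $h^1(f^*T_{Y_0}) = 1$ for some non-constant $f : \PP^1 \to F$, then $F \cong \PP^m$ and $N_{F/Y_0} \cong \Omega^1_{\PP^m}$.}
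\gap

Wilson [Wil] showed that the ample cone of a Calabi--Yau 3-fold can jump only in the presence of a quasi-ruled surface over an elliptic curve. Corollary (3.2) describes the general fibers of the contractions responsible for a jump in any dimension.

Let us sketch the proof of (2.4). By [C-M-S] and Grothendieck's connectedness theorem, each component of $E$ is normalized by $\PP^m$, and a line is determined by its image in $Y$. Assume that two branches of $E$ meet at $y$. We shall find two lines through $y$, one on each branch, whose union deforms to an irreducible curve. Such a deformation lifts to the normalization, and this is absurd.

The union of two lines is obstructed, so the usual smoothing arguments do not apply. We therefore allow a map to jump by a vector $c \in \CC^{2m+1}$ when it passes the neck $uv = \tau$ of the curve. The node can always be smoothed among these generalized maps. The parameter $\tau$ is a section of a negative line bundle on the family of pairs of lines through $y$. Hence this family can be contracted inside the space of generalized maps. After the contraction, the nodal curves form too small a set to be the whole locus $c = 0$. So there are genuine maps with $\tau \neq 0$.

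\vspace{0.3cm}
\begin{center}
{\bf 1. Smoothing of nodal rational curves}
\end{center}

Let $C \subset \PP^1\times\PP^1\times{\mathbf A}^1$ be the closure of the surface $uv = \tau$, regarded as a family of curves over the $\tau$-line. It has two sections $q_1 = (\infty,0)$ and $q_2 = (0,\infty)$. The central fiber $C_0$ is the union of the $u$-line $C'$ and the $v$-line $C''$. Two morphisms $f_1, f_2 : \PP^1 \to Y$ with $f_1(0) = f_2(0)$ define a morphism $f_1\vee f_2 : C_0 \to Y$. We call it {\em smoothable} if it extends to $C\times_{{\mathbf A}^1}T \to Y$ for some non-constant map $(T,0) \to ({\mathbf A}^1,0)$ from a smooth connected curve.
\gap

(1.1) {\em Assumptions}: Let $Y$ be a smooth quasi-projective $n$-fold and $y \in Y$. For $i = 1,2$, let $D_i \subset Y$ be a closed subscheme locally defined by $r_i$ equations, and put
$$ H_i := \{ f \in \Hom(\PP^1,Y) \; ; \; f(\infty) \in D_i \}. $$
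Let $Q_i$ be a non-empty open and closed subset of $\{f \in H_i ; f(0) = y\}$. We assume the following.
\gap

(a) Every $f \in Q_i$ is birational onto its image, $\deg f^*T_Y = k_i$, and $\dim_f H_i \leq n+k_i-r_i$.

(b) There is a finite surjective morphism $w \mapsto f_w$ from the punctured affine cone over a reduced projective scheme to $Q_i$, such that $f_{\lambda w}(u) = f_w(\lambda u)$ for $\lambda \in \CC^*$.

(c) $Q_1\times Q_2$ has a Zariski open neighborhood $S$ in $\{(f_1,f_2) \in H_1\times H_2 ; f_1(0) = f_2(0)\}$ whose image under $(f_1,f_2) \mapsto f_1(0)$ has dimension
$$ \delta < n+k-r-1, \qquad \mbox{where } k := k_1+k_2, \; r := r_1+r_2. $$

{\bf Theorem (1.2)}. {\em Under these assumptions, $f_1\vee f_2$ is smoothable for some $(f_1,f_2) \in Q_1\times Q_2$.}
\gap

As is usual in gluing problems, we first solve the equations up to a finite dimensional error $c$. The main point is the argument in (iv) and (v) which makes the error vanish.
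\gap

{\em Proof}. Put $Q := Q_1\times Q_2$.
\gap

{\bf (i)} {\em Maps with a jump.} Take an affine neighborhood $V$ of $y$ and an \'etale map $z : V \to {\mathbf A}^n$ with $z^{-1}(0) = \{y\}$. Put $\Lambda := \CC[[\tau,c_1,\ldots,c_n]]$ and $S_j := \Spec \Lambda/(\tau,c)^{j+1}$. Since $z$ is \'etale and $c$ is nilpotent, there is a unique $S_j$-automorphism $\theta$ of $V\times S_j$ which is the identity over $S_0$ and satisfies $z\circ\theta = z+c$.

Put $C_j := C\times_{{\mathbf A}^1}S_j$. It has the same underlying space as $C_0$, and its open subsets $U' := C_j\setminus C''$ and $U'' := C_j\setminus C'$ are disjoint. Define a $C_j$-scheme $W_j$ by gluing three charts
$$ Y\times U', \qquad V\times C_j, \qquad Y\times U''. $$
The middle chart is glued to the first along $V\times U'$ by the identity, and to the third along $V\times U''$ by $\theta$. Then $W_j$ is smooth over $C_j$. Over the locus $c = 0$ it is an open subscheme of $Y\times C_j$; in particular it is separated.

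The sections of $W_j \to C_j$ are parametrized by a separated algebraic space locally of finite type over $S_j$ ([Ar, \S 6]). This space is a nilpotent thickening of an open subscheme of $\Hom(C_0,Y)$, hence it is a scheme. Let $M_j$ be its closed subscheme defined by $s(q_1) \in D_1$ and $s(q_2) \in D_2$, where these values are read in the first and the third chart respectively.
\gap

{\bf (ii)} {\em Dimension count.} Let $x = (f_1,f_2) \in Q$ and $f := f_1\vee f_2$. Put $R_x := \varprojlim_j \hat\OO_{M_j,x}$. Local liftings of a section of $W_j \to C_j$ over a small extension form a torsor under $f^*T_Y$. Thus the deformations of the section have tangent space $H^0(C_0,f^*T_Y)$ and obstruction space $H^1(C_0,f^*T_Y)$ relative to $\Lambda$ (cf. [Ko, I.2, II.1.7]). So $R_x$ is the quotient of a power series ring over $\Lambda$ in $h^0(f^*T_Y)$ variables by at most $h^1(f^*T_Y)+r$ equations. Since $\chi(f^*T_Y) = n+k$, every irreducible component of $\Spec R_x$ has dimension at least
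$$ (n+1)+(n+k)-r = 2n+k-r+1. $$

Over the locus $\tau = 0$, a section is a pair of deformations $(g_1,g_2)$ of $(f_1,f_2)$ with $c = z(g_2(0))-z(g_1(0))$. Therefore $R_x/(\tau)$ is the complete local ring of $H_1\times H_2$ at $x$. By (a) it has dimension at most $2n+k-r$. We conclude that {\em $\tau$ vanishes on no irreducible component of $\Spec R_x$.}
\gap

{\bf (iii)} {\em The position of the neck.} Let $s$ be a section over an $S_j$-scheme $\Spec A$. Near the node, $s$ takes values in the middle chart. Since $\tau$ is nilpotent in $A$, there is a unique expansion
$$ z\circ s = a + \sum_{i>0}(a'_iu^i + a''_iv^i), \qquad a, a'_i, a''_i \in A^n, $$
in $(A[[u,v]]/(uv-\tau))^n$. The constant term $a$ commutes with base change, so it defines $n$ regular functions on $M_j$, compatible for all $j$. Where $\tau = 0$ we have $a = z(g_1(0))$. Hence $Q$ is open and closed in the zero set of $(\tau,c,a)$. Let $N_j \subset M_j$ be the part supported on $Q$ of the subscheme defined by $(\tau,c,a)^{j+1}$.

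The torus $(\CC^*)^2$ acts on $C$ by $(u,v,\tau) \mapsto (\lambda u,\mu v,\lambda\mu\tau)$. Hence it acts on $M_j$ and $N_j$, leaving $a$ and $c$ invariant. The action on $N_j$ is free by (a), and it is proper by (b). Let $B_j$ be the quotient algebraic space. Let $\Psi$ be the line bundle on $B_j$ whose local sections are the functions on $N_j$ of weight opposite to that of $\tau$. Thus {\em $\tau$ is a section of $\Psi^{-1}$}.

By (b), $B_j$ is the image of the product of two projective schemes under a finite surjective map. The torus acts on the two cones by $(w_1,w_2) \mapsto (\lambda^{-1}w_1,\mu^{-1}w_2)$, so the pull-back of $\Psi$ to this product is $\OO(1,1)$. Therefore $B_j$ is a projective scheme and $\Psi$ is ample. The $B_j$ form a Noetherian formal scheme $\mathfrak B$ with ideal of definition $(\tau\Psi,c,a)$.
\gap

{\bf (iv)} {\em Contraction.} From now on we assume that no point of $Q$ is smoothable. The ring $R_x/(c)$ is a complete local ring of the scheme of ordinary maps from the fibers of $C \to {\mathbf A}^1$ to $Y$ which send $q_i$ into $D_i$. So $\tau$ is nilpotent in $R_x/(c)$ for all $x \in Q$. It follows that $(a,c)$ is also an ideal of definition of $\mathfrak B$.

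Thus $\mathfrak B$ is proper over $\mathrm{Spf}\,\CC[[a,c]]$ and carries an ample line bundle. By Grothendieck's existence theorem [EGA, 5.1.4, 5.4.5], it is the completion of a projective scheme
$$ \rho : \mathcal B \to \Spec\CC[[a,c]], $$
and $\Psi$ and $\tau$ are defined on $\mathcal B$. The ring $R_x$ is a power series ring in two variables over the complete local ring of $\mathcal B$ at the image of $x$.

Let $\mathcal B'$ be an irreducible component of $\mathcal B$, with the reduced structure. By (ii), $\dim\mathcal B' \geq 2n+k-r-1$ and $\tau$ is non-zero on $\mathcal B'$. The dual of an ample line bundle has no non-zero sections on an integral projective scheme of positive dimension over a field. Hence the generic fiber of $\mathcal B' \to I := \rho(\mathcal B')$ is finite, and $\dim I \geq 2n+k-r-1$. By Krull's principal ideal theorem,
$$ \dim (I\cap\{c = 0\}) \geq n+k-r-1. $$

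{\bf (v)} Let $\Delta \subset {\mathbf A}^n$ be the closure of the set of points $z(g_1(0))$, where $(g_1,g_2) \in S$ and $g_1(0) \in V$. Then $\dim\Delta \leq \delta$. Let $h$ be a polynomial vanishing on $\Delta$. For every $x \in Q$, $h(a)$ is nilpotent in $R_x/(\tau,c)$, hence in $R_x/(c)$. Every closed point of $\mathcal B$ is the image of such an $x$. So $h(a)$ vanishes on the set $\mathcal B\cap\{c = 0\}$, and therefore on $I\cap\{c = 0\}$. This gives $\dim(I\cap\{c = 0\}) \leq \delta$, which contradicts (c). \hspace{0.4cm} Q.E.D.

\vspace{0.3cm}
\begin{center}
{\bf 2. Exceptional loci of flopping contractions}
\end{center}

We begin with two lemmas. The first is the theorem of Cho, Miyaoka and Shepherd-Barron in the form which we need. For the space $\mathrm{RatCurves}^n$ see [Ko, II.2].
\gap

{\bf Lemma (2.1)}. {\em Let $P$ be a normal projective variety of dimension $d$, and let $\mathcal H$ be an irreducible component of $\mathrm{RatCurves}^n(P)$. Assume that the members of $\mathcal H$ through a general point of its locus form a proper family. Then $\dim\mathcal H \leq 2d-2$. If equality holds, then $P \cong \PP^d/\Gamma$ for a finite subgroup $\Gamma \subset PGL(d+1)$, and a general member of $\mathcal H$ is the birational image of a general line. If in addition $\mathcal H$ is proper, then $\Gamma$ is trivial.}
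\gap

{\em Proof}. We may assume $d \geq 2$. Let $x$ be a general point of the locus, and let $\mathcal U_x \to \mathcal H_x$ be the family of members through $x$. By bend and break, $\mathcal U_x \to P$ is finite over $P\setminus\{x\}$. This gives the inequality. In the case of equality, two general points of $P$ are joined by a member of $\mathcal H$.

Now [C-M-S, Theorem 0.2] says that a normal projective $d$-fold with a closed, irreducible, maximal, doubly dominant family of rational curves which is unsplit at a general point is a finite quotient $\PP^d/\Gamma$, and that the branch locus has codimension at least 2. The inverse image of the branch locus in $\mathcal U_x$ has dimension at most $d-2 < \dim\mathcal H_x$. So a general member of $\mathcal H$ avoids the branch locus, and lifts to a rational curve of some degree $l$ in $\PP^d$. The deformations of this curve descend to $P$. Hence $(d+1)(l+1)-4 \leq 2d-2$, that is, $l = 1$.

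An element $\gamma \neq 1$ of $\Gamma$ acts non-trivially on the line joining two eigenvectors with distinct eigenvalues. The direct image of this line is a non-reduced cycle which is a limit of members of $\mathcal H$. This is impossible if $\mathcal H$ is proper. \hspace{0.4cm} Q.E.D.
\gap

{\bf Lemma (2.2)}. {\em Let $Y$ be a smooth quasi-projective $n$-fold, and let $f : \PP^1 \to Y$ satisfy $\deg f^*K_Y = 0$. Let $R$ be the complete local ring of $\Hom(\PP^1,Y)$ at $f$. Then every irreducible component of $\Spec R$ has dimension at least $n$, and $\Spec R$ remains connected after removing any closed subset of dimension at most $n-2$. If $\dim R = n$, then $R$ is a complete intersection.}
\gap

{\em Proof}. $R$ is the quotient of a power series ring in $h^0(f^*T_Y)$ variables by $h^1(f^*T_Y)$ equations ([Ko, II.1.7]), and $\chi(f^*T_Y) = n$. The assertion on connectedness is then Grothendieck's theorem [SGA, XIII, 2.1]. The others follow from Krull's theorem. \hspace{0.4cm} Q.E.D.
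\gap

In the rest of this section, $\pi : Y \to X$ is an isolated crepant contraction with $\dim E = m \geq 2$ and $\dim Y = n = 2m+1$. We may assume that $X$ is affine, so that every complete curve of $Y$ lies in $E$. Note that $E$ is connected. Denote by $E^0$ the smooth locus of $E$ and by $\nu : P \to E$ the normalization. Put $\Sigma := \nu^{-1}(E\setminus E^0)$.
\gap

{\bf Proposition (2.3)}. {\em $P$ is a disjoint union of copies of $\PP^m$. Let $L$ be the scheme of morphisms $\PP^1 \to P$ of degree one. Then the map
$$ \varphi : L \to \Hom(\PP^1,Y), \qquad \ell \mapsto \nu\circ\ell $$
is finite and injective, and its image is a union of connected components. Each $\varphi(\ell)$ is birational onto its image.}
\gap

{\em Proof}. Let $E_i$ be an irreducible component of $E$, with normalization $P_i$. Take an effective divisor $D$ on $Y$ such that $-D$ is $\pi$-ample. By [Ka 2, Theorem 1], applied to the log terminal pair $(Y,\epsilon D)$, $E_i$ is covered by rational curves. Fix an ample divisor on $Y$, and let $d_i$ be the least degree of a non-constant map $\PP^1 \to Y$ whose image meets $E_i\cap E^0$.

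Let $V$ be any irreducible component of $\Hom(\PP^1,Y)$ containing such a map of degree $d_i$. Then $\dim V \geq n$. A general member of $V$ meets $E_i\cap E^0$, so it is birational onto its image and lifts to $P_i$. These lifts lie in a component $\mathcal H$ of $\mathrm{RatCurves}^n(P_i)$ of dimension at least $n-3 = 2m-2$. By the choice of $d_i$, $\mathcal H$ satisfies the assumption of (2.1). Hence $\dim E_i = m$ and $\dim V = n$. Moreover $P_i = \PP^m/\Gamma$, and a general member of $V$ comes from a line.

Fix one such presentation, with branch locus of codimension at least 2, and let $\nu_i : \PP^m \to Y$ be the induced finite map. By the proof of (2.1), the same presentation serves for every $V$. Let $L_i$ be the $n$-dimensional variety of degree one maps $\PP^1 \to \PP^m$. Composition with $\nu_i$ gives a quasi-finite map $\varphi_i : L_i \to \Hom(\PP^1,Y)$. It is also proper, by the valuative criterion, because $\nu_i$ is finite and $\PP^1$ over a discrete valuation ring is normal. Therefore $V = \varphi_i(L_i)$. In particular $V$ is unique.

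Let $L'_i \subset L_i$ be the set of lines which are mapped into $E\setminus E^0$. The lines in a subvariety of $\PP^m$ of dimension at most $m-1$ depend on at most $2m-4$ parameters. So $\dim L'_i \leq n-2$. By the uniqueness of $V$, the other components of $\Hom(\PP^1,Y)$ can meet $V$ only along $\varphi_i(L'_i)$. By (2.2) they do not meet $V$ at all. Thus $V$ is a connected component.

Suppose that a member of $V$ has degree $l \geq 2$ onto its image. By deforming both the normalization map of the image and the covering map, we get $\dim V \geq n+(2l+1)-3 > n$. This is a contradiction, so all members of $V$ are birational onto their images. As in the proof of (2.1), it follows that $\Gamma$ is trivial.

It remains to prove that $\varphi$ is injective. Put $L' := \bigcup L'_i$. A map which meets $E^0$ has only one lift to $P$. Suppose that $\varphi^{-1}(f)$ has more than one point. The formal germ of $\Hom(\PP^1,Y)$ at $f$ is the union of the images of the germs of $L$ at these points. These images have dimension $n$, and they meet each other only along $\varphi(L')$. This contradicts (2.2). \hspace{0.4cm} Q.E.D.
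\gap

{\bf Theorem (2.4)}. {\em $E$ is irreducible, and $\nu : \PP^m \to E$ is a homeomorphism.}
\gap

{\em Proof}. Since $E$ is connected, it is enough to prove that
$$ \Delta := \{(p_1,p_2) \in P\times P \; ; \; p_1 \neq p_2, \; \nu(p_1) = \nu(p_2)\} $$
is empty. Assume the contrary. The projections of $\Delta$ are quasi-finite with image in $\Sigma$, so $\dim\Delta \leq m-1$. For $p \in P$, let $\Sigma(p)$ be the union of the lines through $p$ contained in $\Sigma$.
\gap

{\bf Claim}. {\em If $\dim\Delta = m-1$, then $\dim\Sigma(p_2) \leq m-2$ for some $(p_1,p_2) \in \Delta$.}
\gap

{\em Proof}. Take a general point $(p_1,p_2)$ of an $(m-1)$-dimensional component of $\Delta$. Then $p_i$ is a general point of an $(m-1)$-dimensional component $\Sigma_i$ of $\Sigma$. If the claim fails, then by symmetry $\Sigma(p_i) = \Sigma_i$ for $i = 1,2$. A hypersurface which is a cone over a smooth point of it is a hyperplane. So $\Sigma_1$ and $\Sigma_2$ are hyperplanes. They have the same image in $E$; let $F$ be its normalization.

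The lines of $\Sigma_i$ are mapped birationally to a proper family of rational curves on $F$, of dimension $2m-4$. This family is a component of $\mathrm{RatCurves}^n(F)$. Indeed, by (2.3) every deformation of its members comes from a line in $\Sigma$, and such lines depend on at most $2m-4$ parameters. By (2.1), $F \cong \PP^{m-1}$ and these curves are lines. Hence both maps $\Sigma_i \to F$ are linear isomorphisms.

Since $p_1$ and $p_2$ are general, they have the same image in $F$. A parametrized line of $F$ through this point lifts to $\ell_1, \ell_2 \in L$ with $\ell_i(0) = p_i$. Then $\varphi(\ell_1) = \varphi(\ell_2)$, which contradicts (2.3). \hspace{0.4cm} Q.E.D.
\gap

If $\dim\Delta = m-1$, take $(p_1,p_2)$ as in the Claim and put $r_2 := m-1$. If $\dim\Delta \leq m-2$, take any $(p_1,p_2) \in \Delta$ and put $r_2 := m$. In both cases put $r_1 := 1$ and $y := \nu(p_1)$. Let $D_i \subset Y$ be the intersection of $r_i$ general very ample divisors. Then $y \notin D_i$, and $\nu^{-1}(D_i)$ is non-empty of codimension $r_i$ in each component of $P$. Since $\dim\Sigma(p_2) < r_2$, $\nu^{-1}(D_2)$ is disjoint from $\Sigma(p_2)$. Put
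$$ Q_i := \varphi(\{\ell \in L \; ; \; \ell(0) = p_i, \; \ell(\infty) \in \nu^{-1}(D_i)\}). $$

Let us check the assumptions (1.1). By (2.3), $\varphi$ is a universal homeomorphism onto an open and closed subscheme of $\Hom(\PP^1,Y)$. Hence $Q_i$ is open and closed in $\{f \in H_i ; f(0) = y\}$, and (a) holds with $k_i = 0$. Fix a vector $\hat p_i$ representing $p_i$. The lines defining $Q_i$ are the maps $u \mapsto [\hat p_i+uw]$, where $w$ runs through the punctured cone over the part of $\nu^{-1}(D_i)$ in the component of $P$ containing $p_i$. This gives (b). For (c), let $S$ be defined by the open condition $\ell_1(0) \neq \ell_2(0)$. Then
$$ \delta \leq \dim\Delta < 2m-1-r_2 = n-r-1. $$

By (1.2), there are $f_i = \varphi(\ell_i) \in Q_i$ such that $f_1\vee f_2$ extends to the normal irreducible surface $C\times_{{\mathbf A}^1}T$. This surface is mapped into $E$. Its image meets $E^0$, because $\ell_2$ is not contained in $\Sigma$. Hence the map lifts to $P$.

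On $C''$ the lift is $\ell_2$, so it sends the node to $p_2$. On $C'$ it is therefore a map $g : \PP^1 \to P$ with $\nu\circ g = f_1$ and $g(0) = p_2$. If $g$ has degree $l$, its deformations give $(m+1)(l+1)-1 \leq \dim_{f_1}\Hom(\PP^1,Y) = n$. So $l = 1$. Now $\varphi(g) = \varphi(\ell_1)$ and $g(0) \neq \ell_1(0)$, which contradicts (2.3). \hspace{0.4cm} Q.E.D.
\gap

Since $\nu$ is finite and bijective, every morphism from a normal variety to $E$ lifts uniquely to $P = \PP^m$.
\gap

{\bf Theorem (2.5)}. {\em Assume that there is a morphism $f : \PP^1 \to E$ with
$$ f^*T_Y \cong \OO(2)\oplus\OO(1)^{\oplus m-1}\oplus\OO^{\oplus e}\oplus\OO(-1)^{\oplus m+1-2e}\oplus\OO(-2)^{\oplus e}, \quad e = 0 \mbox{ or } 1. $$
Then $E \cong \PP^m$, and $N_{E/Y}$ is isomorphic to $\OO(-1)^{\oplus m+1}$ or $\Omega^1_{\PP^m}\oplus\OO$.}
\gap

{\em Proof}. Put $W := \nu^*T_Y$, and let $N$ be the cokernel of the injection $T_P \to W$.
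\gap

{\bf (i)} {\em The general line.} If the lift of $f$ to $P$ has degree $l$, then $(m+1)(l+1)-1 \leq h^0(f^*T_Y) \leq 2m+2$. So $l = 1$. By semicontinuity, a general line $\ell$ satisfies $h^0(W(-1)\vert_\ell) \leq m+1$ and $h^1(W\vert_\ell) \leq 1$.

The positive part of $W\vert_\ell$ has degree at most $m+1$, and it contains $T_P\vert_\ell = \OO(2)\oplus\OO(1)^{\oplus m-1}$. Hence they coincide. So $\nu$ is unramified along $\ell$, and the ramification locus of $\nu$ has codimension at least 2. After replacing $e$ by its generic value, we have
$$ N\vert_\ell \cong \OO^{\oplus e}\oplus\OO(-1)^{\oplus m+1-2e}\oplus\OO(-2)^{\oplus e}, \qquad e = 0 \mbox{ or } 1. $$

{\bf (ii)} {\em The scheme of lines.} Let $M$ be the quotient of the open subscheme $\varphi(L)$ of $\Hom(\PP^1,Y)$ by the free action of $\mathrm{Aut}(\PP^1)$. It is a connected component of the moduli scheme of stable maps. By (2.2) it is a local complete intersection of dimension $2m-2$. It may be non-reduced.

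Let $G$ be the Grassmannian of lines in $P$. We have a finite bijective map $\gamma : G \to M$. It is unramified at every line which is not contained in the ramification locus of $\nu$. Thus $\gamma$ identifies $G$ with $M_{red}$ over an open set $U$ whose complement has codimension at least 2.

The usual obstruction theory of $M$ (cf. [B-F, \S 6]) maps isomorphically to its cotangent complex, because both are perfect of amplitude $[-1,0]$ and of the same rank. Let $p$ and $q$ be the projections from the universal line to $G$ and $P$. Then the cone of the map from $T_G$ to the pull-back of the tangent complex of $M$ is
$$ \mathcal K := Rp_*q^*N. $$
This is a perfect complex of rank 0. Let $\mathfrak n$ be the nilradical of $\OO_M$. On $U$ we have $\mathcal H^0(\mathcal K) = (\mathfrak n/\mathfrak n^2)^*$ and $\gamma^*\omega_M = \omega_G\otimes(\det\mathcal K)^{-1}$. Since $\mathcal Hom(\OO_G,\omega_M) = \omega_G$, we get
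$$ \mathrm{Ann}(\mathfrak n) \cong \det\mathcal K \quad \mbox{on } U. $$
Let $k$ be the length of $\OO_M$ at the generic point, and put $A := \CC[t]/(t^k)$. Note that $k = 1$ if and only if $e = 0$.
\gap

{\bf Claim 1}. {\em Assume $e = 1$. Let $\Pi \subset P$ be a general plane and $\ell \subset \Pi$ a general line. Then $H^i(\Pi,N(-1)) = 0$ and $H^i(\Pi,N) \cong H^i(\ell,N)$ for all $i$.}
\gap

{\em Proof}. Let $\mathfrak n_i \subset \OO_M$ be the ideal of functions which lie in $\mathfrak n^i$ at the generic point. Since $e = 1$, $\mathfrak n$ is generically principal. So $\mathcal G_i := \mathfrak n_i/\mathfrak n_{i+1}$ is a torsion free $\OO_U$-module of rank one for $0 \leq i \leq k-1$. We may assume that it is invertible, by removing from $U$ a subset of codimension at least 2. Since $M$ has no embedded points, $\mathfrak n_k = 0$ and $\mathcal G_{k-1} = \mathrm{Ann}(\mathfrak n)$.

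Let $B \cong \PP^1$ be the pencil of lines in $\Pi$ through a general point. Since $G$ is homogeneous, $B \subset U$. By computing on the blow-up of $\Pi$ at this point, we have
$$ R\Gamma(B,\mathcal K\vert_B) = R\Gamma(\Pi,N), \qquad R\Gamma(B,\mathcal K\vert_B(-1)) = R\Gamma(\Pi,N(-1)). \eqno(*) $$

The sheaf $N\vert_\Pi$ has homological dimension at most one and is locally free outside a finite set. So it is torsion free, and $H^0(\Pi,N(-1)) = 0$ by (i). Since $\mathcal G_1^*\vert_B$ is a subsheaf of $\mathcal H^0(\mathcal K\vert_B)$, $(*)$ gives $\deg_B\mathcal G_1 \geq 0$. The multiplication maps $\mathcal G_1\otimes\mathcal G_i \to \mathcal G_{i+1}$ are generically isomorphisms for $i \leq k-2$. Hence
$$ 0 \leq \deg_B\mathcal G_1 \leq \cdots \leq \deg_B\mathcal G_{k-1} = \deg_B\det\mathcal K = \chi(\Pi,N). $$

On the other hand, $H^2(\Pi,W)$ is dual to $H^0(\Pi,W^*(-3))$, which vanishes by (i). So $\Hom(\Pi,Y)$ has dimension at least $\chi(\Pi,W)$ at $\nu\vert_\Pi$. All nearby maps lift to linear maps $\Pi \to P$, and these depend on $3m+2 = \chi(\Pi,T_P)$ parameters. Therefore $\chi(\Pi,N) \leq 0$.

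It follows that all $\mathcal G_i$ have degree zero on $B$, and that $\mathcal G_1^{\otimes i} \to \mathcal G_i$ is an isomorphism along $B$ for $i \leq k-1$. Then $\mathfrak n$ is locally principal along $B$. So the cohomology sheaves of $\mathcal K$ in degrees 0 and 1 are invertible near $B$. They have degree zero on $B$, because so do $\mathcal G_1$ and $\det\mathcal K$. Thus $\mathcal K\vert_B \cong \OO\oplus\OO[-1]$, and the claim follows from $(*)$. \hspace{0.4cm} Q.E.D.
\gap

{\bf Claim 2}. {\em The map $\gamma$ extends to an isomorphism $G\times\Spec A \cong M$. If $e = 1$, there is a section $s \in H^0(P,N)$ which spans the normal space of $G$ in $M$ at every point.}
\gap

{\em Proof}. It is enough to construct an extension $\Phi : G\times\Spec A \to M$ which is an isomorphism in codimension one. Indeed, $\Phi$ is finite and both sides are Cohen--Macaulay. If $e = 0$, then $M$ is reduced and we take $\Phi = \gamma$.

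Assume $e = 1$. Since $H^0(\ell,N(-j)) = 0$ for $j \geq 1$, the maps $H^1(\Pi,N(-j-1)) \to H^1(\Pi,N(-j))$ are injective. By Claim 1, $H^1(\Pi,N(-j)) = 0$ for all $j \geq 1$.

Take a general flag $\Pi = P_2 \subset P_3 \subset \cdots \subset P_m = P$ of linear subspaces. For $i \geq 3$, the sequence $0 \to T_P \to W \to N \to 0$ shows that $H^1(P_i,N(-j)) = 0$ for $j \gg 0$. By induction on $i$ and descending induction on $j$, this holds for all $j \geq 1$. Together with Claim 1, we see that $H^0(P,N) \to H^0(\ell,N)$ is surjective and $H^1(P,N) \to H^1(\ell,N)$ is injective. The same holds for $W$, because $H^1(P,T_P) = 0$ and $H^0(P,T_P) \to H^0(\ell,T_P)$ is surjective.

Therefore the restriction from infinitesimal deformations of $\nu : P \to Y$ to those of $\nu\vert_\ell$ is smooth. At the general point $[\ell]$, $M$ is formally isomorphic to $G\times\Spec A$. So $\nu\vert_\ell$ has a deformation over $A$ whose first order term generates $H^0(\ell,N)$. We lift it to a deformation of $\nu$ over $A$. This defines $\Phi$, and its first order term gives $s \in H^0(P,N)$.

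By the proof of Claim 1, the cohomology sheaves of $\mathcal K$ are invertible on a neighborhood of $B$. The complement of this neighborhood has codimension at least 2, since $B$ meets every divisor of $G$. There $s$ is a non-zero section of the degree zero line bundle $\mathcal H^0(\mathcal K)$, so it vanishes nowhere. Hence $\Phi$ is a closed immersion in codimension one. Both sides have generic length $k$, and $M$ has no embedded points. So $\Phi$ is an isomorphism in codimension one. \hspace{0.4cm} Q.E.D.
\gap

{\bf (iii)} Suppose that $\nu$ is ramified at $x$, and let $\ell$ be a general line through $x$. Then $N\otimes\OO_\ell$ has a non-zero torsion section. By Claim 2, $H^0(N\otimes\OO_\ell)$ is zero if $e = 0$, and is spanned by $s\vert_\ell$ if $e = 1$. But $s\vert_\ell$ is not a torsion section, because $\ell$ contains a general point of $P$. This is a contradiction. Hence $\nu$ is unramified. By (2.4) it is an isomorphism, and $N = N_{E/Y}$.

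By Claim 2, $h^0(N\vert_\ell) = e$ for {\em every} line $\ell$. So $N$ is a uniform bundle with the splitting type given in (i). If $e = 0$, then $N(1)$ is trivial on all lines, hence trivial ([O-S-S, I, 3.2.1]).

If $e = 1$, then $s$ vanishes nowhere, and $N/\OO$ is a uniform bundle of rank $m$ and of type $(-1,\ldots,-1,-2)$. A uniform bundle of rank $m$ on $\PP^m$ is a sum of line bundles, or a twist of $T_{\PP^m}$ or $\Omega^1_{\PP^m}$ ([E-H-S]). A sum of line bundles is excluded, because $H^1(\Pi,N) \neq 0$ by Claim 1. By the splitting type, $N/\OO \cong \Omega^1_{\PP^m}$. The extension splits because $H^1(T_{\PP^m}) = 0$. \hspace{0.4cm} Q.E.D.
\gap

{\bf Example (2.6)}. Let $x_0,\ldots,x_m$ be homogeneous coordinates of $\PP^m$, and let $y_0,\ldots,y_m$ be the fiber coordinates of $\OO(-1)^{\oplus m+1}$. For $k \geq 1$, let $Y_k$ be the hypersurface
$$ x_0y_0+\cdots+x_my_m = t^k $$
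in the product of this bundle and the $t$-line. Then $Y_k$ is a smooth $(2m+1)$-fold with trivial canonical bundle. The functions $x_iy_j$ and $t$ define an isolated crepant contraction with $E = \{y = t = 0\} \cong \PP^m$. The normal bundle is $\OO(-1)^{\oplus m+1}$ for $k = 1$ and $\Omega^1_{\PP^m}\oplus\OO$ for $k \geq 2$.

When $m = 1$, assumption (1.1)(c) for two flopping curves reads $\delta < 0$, so it never holds. Indeed, a small resolution of $xy = z^l-w^l$ contracts a chain of $l-1$ curves.

\vspace{0.3cm}
\begin{center}
{\bf 3. Contractions which deform to isomorphisms}
\end{center}

Let $\mathcal Y \to T$ be a smooth projective family of $n$-folds over a smooth pointed curve $(T,0)$. The use of the hard Lefschetz theorem in the next proof is due to Wi\'sniewski [Wi 1, Wi 2].
\gap

{\bf Theorem (3.1)}. {\em Let $\Pi : \mathcal Y \to \mathcal X$ be a crepant contraction over $T$, with $\mathcal X$ projective over $T$, which is an isomorphism over $T\setminus\{0\}$. Let $Z$ be an irreducible component of the image of the exceptional locus, let $F$ be the reduced fiber over a general point of $Z$, and put $m = \dim F$. Then $\dim Z = n-2m$. If $m \geq 2$, then $F$ is irreducible and homeomorphic to $\PP^m$. If moreover $Z$ is a point and $h^1(f^*T_{Y_0}) = 1$ for some non-constant $f : \PP^1 \to F$, then $F \cong \PP^m$ and $N_{F/Y_0} \cong \Omega^1_{\PP^m}$.}
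\gap

{\em Proof}. Let $H$ be the pull-back of a relatively ample divisor on $\mathcal X$. It is ample on $Y_t$ for $t \neq 0$. Since the family is topologically locally trivial, the hard Lefschetz theorem holds for $H\vert_{Y_0}$.

Take a component $S \subset Y_0$ of $\Pi^{-1}(Z)$ of dimension $\dim Z+m$, and put $j := 2\dim S-n$. The class $[S] \in H^{n-j}(Y_0,{\mathbf Q})$ is non-zero. If $j > \dim Z$, then $H^j\cdot[S] = 0$, which is impossible. Hence $\dim Z \leq n-2m$.

Cut $\mathcal X$ by $\dim Z$ general very ample divisors. By Bertini's theorem, near a general point of $Z$ we obtain an isolated crepant contraction of a smooth variety of dimension $n+1-\dim Z \geq 2m+1$, with exceptional locus $F$. By the Ionescu--Wi\'sniewski inequality this dimension is equal to $2m+1$. So $\dim Z = n-2m$, and (2.4) applies if $m \geq 2$.

For the last statement, note that $h^0(f^*T_{Y_0}) = 2m+1$. As in (i) of the proof of (2.5), $f$ comes from a line of $\PP^m$. By semicontinuity, a general line $\ell$ satisfies $h^0(\nu^*T_{Y_0}\vert_\ell) \leq 2m+1 = h^0(T_{\PP^m}\vert_\ell)$. So the cokernel of $T_{\PP^m}\vert_\ell \to \nu^*T_{Y_0}\vert_\ell$ has no sections. It has rank $m$ and degree $-m-1$, hence it is $\OO(-1)^{\oplus m-1}\oplus\OO(-2)$. Since $\nu^*T_{\mathcal Y}\vert_\ell$ is an extension of $\OO$ by $\nu^*T_{Y_0}\vert_\ell$, it has one of the two splitting types in (2.5).

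Thus $F \cong \PP^m$, and $N_{F/Y_0}$ is the kernel of a surjection from $\OO(-1)^{\oplus m+1}$ or $\Omega^1_{\PP^m}\oplus\OO$ to $\OO$. In the first case the kernel is $\Omega^1_{\PP^m}$ by the Euler sequence. In the second case the surjection is non-zero on the summand $\OO$, because every vector field on $\PP^m$ has a zero. So the kernel is again $\Omega^1_{\PP^m}$. \hspace{0.4cm} Q.E.D.
\gap

{\bf Corollary (3.2)}. {\em Assume that the canonical bundles of the fibers of $\mathcal Y \to T$ are numerically trivial. Let $\mathcal L$ be a line bundle on $\mathcal Y$ which is ample on $Y_t$ for $t \neq 0$, but not on $Y_0$. Then $Y_0$ has a non-trivial birational contraction with the following property. Each irreducible component of the image of the exceptional locus has even codimension $2m$, and the general fiber over it has dimension $m$. If $m \geq 2$, this fiber is irreducible and homeomorphic to $\PP^m$.}
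\gap

{\em Proof}. We may assume that $T$ is affine. Since $\mathcal L$ is big over $T$, it is ${\mathbf Q}$-linearly equivalent to an effective ${\mathbf Q}$-divisor $D$, and $(\mathcal Y,\epsilon D)$ is log terminal for small $\epsilon > 0$. Let $\mathcal A$ be relatively ample, and let $s \geq 0$ be the least number such that $\mathcal L+s\mathcal A$ is nef over $T$. By the rationality theorem $s$ is rational, and by the base point free theorem $\mathcal L+s\mathcal A$ is semi-ample over $T$ ([K-M-M, 4-1-1, 3-1-1]).

This divisor is ample on $Y_t$ for $t \neq 0$. On $Y_0$ it is not ample, but it has positive self-intersection number. So it defines a crepant contraction $\Pi$ as in (3.1). The Stein factorization of $\Pi\vert_{Y_0}$ is birational and has the same fibers as $\Pi\vert_{Y_0}$. It is the required contraction. \hspace{0.4cm} Q.E.D.

\vspace{0.3cm}
\begin{center}
{\bf References}
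\end{center}

\begin{description}
\item[{[A-W]}] Andreatta, M., Wi\'sniewski, J.A.: A view on contractions of higher dimensional varieties. Proc. Sympos. Pure Math. {\bf 62}, Part 1 (1997), 153--183.
\item[{[Ar]}] Artin, M.: Algebraization of formal moduli I. In: Global Analysis, Univ. Tokyo Press (1969), 21--71.
\item[{[B-F]}] Behrend, K., Fantechi, B.: The intrinsic normal cone. Invent. Math. {\bf 128} (1997), 45--88.
\item[{[C-M-S]}] Cho, K., Miyaoka, Y., Shepherd-Barron, N.I.: Characterizations of projective space and applications to complex symplectic manifolds. Adv. Stud. Pure Math. {\bf 35} (2002), 1--88.
\item[{[E-H-S]}] Elencwajg, G., Hirschowitz, A., Schneider, M.: Les fibr\'es uniformes de rang au plus $n$ sur $\PP_n(\CC)$ sont ceux qu'on croit. Progr. Math. {\bf 7} (1980), 37--63.
\item[{[EGA]}] Grothendieck, A.: \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie. Publ. Math. IHES {\bf 11} (1961).
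\item[{[SGA]}] Grothendieck, A.: Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2). North-Holland (1968).
\item[{[H-N]}] H\"oring, A., Novelli, C.: Mori contractions of maximal length. Publ. RIMS {\bf 49} (2013), 215--228.
\item[{[Io]}] Ionescu, P.: Generalized adjunction and applications. Math. Proc. Cambridge Philos. Soc. {\bf 99} (1986), 457--472.
\item[{[Ka 1]}] Kawamata, Y.: Small contractions of four dimensional algebraic manifolds. Math. Ann. {\bf 284} (1989), 595--600.
\item[{[Ka 2]}] Kawamata, Y.: On the length of an extremal rational curve. Invent. Math. {\bf 105} (1991), 609--611.
\item[{[K-M-M]}] Kawamata, Y., Matsuda, K., Matsuki, K.: Introduction to the minimal model problem. Adv. Stud. Pure Math. {\bf 10} (1987), 283--360.
\item[{[Ko]}] Koll\'ar, J.: Rational curves on algebraic varieties. Springer (1996).
\item[{[La]}] Laufer, H.: On $\CC\PP^1$ as an exceptional set. Ann. of Math. Stud. {\bf 100} (1981), 261--275.
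\item[{[L-L]}] Li, D., Li, Y.: Isolated symplectic singularities admitting symplectic resolutions. arXiv:2611.04630.
\item[{[O-S-S]}] Okonek, C., Schneider, M., Spindler, H.: Vector bundles on complex projective spaces. Birkh\"auser (1980).
\item[{[Re]}] Reid, M.: Minimal models of canonical 3-folds. Adv. Stud. Pure Math. {\bf 1} (1983), 131--180.
\item[{[W-W]}] Wierzba, J., Wi\'sniewski, J.A.: Small contractions of symplectic 4-folds. Duke Math. J. {\bf 120} (2003), 65--95.
\item[{[Wil]}] Wilson, P.M.H.: The K\"ahler cone on Calabi--Yau threefolds. Invent. Math. {\bf 107} (1992), 561--583; Erratum, ibid. {\bf 114} (1993), 231--233.
\item[{[Wi 1]}] Wi\'sniewski, J.A.: On deformation of nef values. Duke Math. J. {\bf 64} (1991), 325--332.
\item[{[Wi 2]}] Wi\'sniewski, J.A.: Cohomological invariants of complex manifolds coming from extremal rays. Asian J. Math. {\bf 2} (1998), 289--301.
\end{description}

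\end{document}
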